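\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{algorithmic,algorithm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}

\title{Hooked on Paths: Approximating low-degree group Steiner trees in general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the minimum degree group Steiner tree problem. Its input is an undirected $n$-node graph with $m$ groups of vertices, and it asks for a tree of smallest maximum degree that meets every group. It contains set cover, even on stars. Polylogarithmic approximations were known for graphs of bounded treewidth, but for general graphs they required quasi-polynomial time.

Our main result is a deterministic polynomial time $(\ln m+4)$-approximation for all undirected graphs. This is optimal, including the leading constant, unless $P=NP$. We start from the way Iglesias, Rajaraman, Ravi and Sundaram spread rumors in planar graphs: a separator made of paths adds little to any degree, and a linear program can decide what to attach to it. When only degrees matter, the paths need not be shortest, and every graph has such separators. The same method finds a tree on $k$ of the given terminals whose maximum degree is within an \emph{additive} $3$ of optimal. No polylogarithmic factor was known for that problem in polynomial time either.

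We also give a separator theorem for general graphs that controls distances as well as degrees. It yields an $O(\log^4 t)$-approximation for informing $k$ out of $t$ terminals in the undirected telephone model, where the best polynomial time ratio was $O(k^\epsilon)$. Finally, we give a polylogarithmic bicriteria approximation for group Steiner trees with both degree bounds and edge costs.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Low-degree trees are well understood when the vertices to be connected are given in advance. The maximum degree of a spanning or Steiner tree can be minimized to within one~\cite{FR}, and for spanning trees this remains true under a bound on the cost~\cite{SL}. Much less is known when the algorithm must also choose which vertices to connect.

The basic problem of this kind is the {\bf minimum degree group Steiner tree problem}. We are given an undirected graph $G=(V,E)$ on $n$ vertices and groups $R_1,\dots,R_m\subseteq V$, and we want a tree of minimum maximum degree that contains a vertex of every group. In the {\bf degree-bounded group Steiner tree problem}, edges have nonnegative costs, each vertex $v$ has an integer bound $b_v\ge1$, and we want the cheapest such tree that \emph{respects} $b$, that is, has degree at most $b_v$ at each $v$. Hajiaghayi~\cite{Haj} asked in 2016 for approximations to group Steiner trees under degree constraints. The question was taken up in~\cite{KN,Guo,DKL}, but to our knowledge no polynomial time polylogarithmic approximation was known for general graphs, even without costs.

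Throughout, the tree must contain a given root $r$, and $G$ is connected. Unrooted problems are solved by trying every root, and the maximum degree is minimized by trying every uniform bound. Logarithms are binary and are taken to be at least $1$ inside $O(\cdot)$.

\subsection{An optimal approximation for minimum degree group Steiner trees.}

\begin{theorem}
\label{thm:main}
There is a deterministic polynomial time algorithm that, whenever some tree respecting $b$ meets all $m$ groups, finds a tree meeting all groups in which every vertex $v$ has degree at most $(\ln m+2)\,b_v+4$. In particular, minimum degree group Steiner tree has a $(\ln m+4)$-approximation in all undirected graphs.
\end{theorem}

On a star the problem is set cover with $m$ elements, so a ratio of $(1-\epsilon)\ln m$ is NP-hard to achieve for every fixed $\epsilon>0$~\cite{DS}. Theorem~\ref{thm:main} therefore determines the approximability of the problem.

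Our starting point is the algorithm of Iglesias, Rajaraman, Ravi and Sundaram~\cite{IRRS} for multicommodity multicast in planar graphs. They split the graph recursively along three shortest paths. Such a separator may have many vertices, but all of it can be used at constant degree. What remains is to get on and off the separator, and they let a linear program decide this.

That algorithm needs planarity because its paths must be shortest. Without this requirement, path separators are always available: in a depth-first search tree, the path above a vertex separates the subtree of that vertex from the rest of the graph. We let an LP \emph{hook} each subtree it uses to one vertex of this path. A hook always leads to an ancestor, so fixing the hooks produces a tree on which the fractional solution still covers every group. The resulting reduction from graphs to trees costs only an additive constant in the degrees.

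\subsection{An additive approximation for Steiner $k$-trees.}

In the {\bf minimum degree Steiner $k$-tree problem} the tree must contain at least $k$ of a given set of terminals~\cite{KKN,KN}. It includes the Hamiltonian path problem, so the best one can hope for is an additive error of one. We come within two of that.

\begin{theorem}
\label{thm:ktree}
There is a deterministic polynomial time algorithm that, whenever some tree respecting $b$ contains $k$ terminals, finds a tree with at least $k$ terminals in which every vertex $v$ has degree at most $b_v+3$.
\end{theorem}

\subsection{Short separators and telephone $k$-multicast.}

In the {\bf telephone $k$-multicast problem}~\cite{HKR}, the root holds a message, in each round every informed vertex may call one neighbor, and any $k$ of the $t$ terminals must be informed as early as possible. Here the depth of the tree matters too, and depth-first paths are too long. We show that every graph has a connected subgraph of logarithmic degree and small diameter whose removal leaves no small ball with a majority of the terminals (Lemma~\ref{lem:sep}). It takes the place of the three shortest paths of~\cite{IRRS}.

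\begin{theorem}
\label{thm:depth}
Let the edges have nonnegative lengths and let $t=|\{r\}\cup\bigcup_iR_i|$. Suppose that some tree of depth at most $L$ respects $b$ and meets $k$ of the groups. A randomized polynomial time algorithm finds, with high probability, a tree that meets at least $k$ groups, has depth $O(L\log^4t)$, and has degree $O(b_v\log t\log k)$ at every $v$. Consequently, undirected telephone $k$-multicast has a randomized $O(\log^4t)$-approximation.
\end{theorem}

\subsection{Edge costs.}

With costs, a separator can no longer be bought outright. We handle this case by a separate argument based on a decomposition from oblivious routing.

\begin{theorem}
\label{thm:cost}
There is a randomized polynomial time algorithm for degree-bounded group Steiner tree in general graphs that, with constant probability, finds a tree meeting all groups with cost $O(\log^5n\log m)\cdot OPT$ and degree $O(\log^5n\log m)\cdot b_v$ at every $v$.
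\end{theorem}

We do not claim that the exponents in Theorems~\ref{thm:depth} and~\ref{thm:cost} are tight, and we do not bound cost, degree and depth all at once.

\subsection{Previous Work}

\textbf{Group Steiner trees with degree bounds.} Without degree bounds, Garg, Konjevod and Ravi~\cite{GKR} gave a polylogarithmic approximation by rounding an LP on trees and embedding general graphs into trees. Such embeddings do not preserve degrees. On trees, Kortsarz and Nutov~\cite{KN} obtained cost ratio $O(\log n\log m)$ with degree violation $O(\log^2n)$, and Guo, Kortsarz, Laekhanukit, Li, Vaz and Xian~\cite{Guo} reduced the violation to $O(\log n)$. For bounded treewidth, \cite{KN} gives ratio $O(\log^3n)$ for the minimum degree, and Dinitz, Kortsarz and Li~\cite{DKL} give $O(\log^2n)$ for both cost and degree. For general graphs, the directed Steiner tree algorithm of~\cite{Guo} violates degrees by $O(\log^2n)$ in quasi-polynomial time. The framework of Bamas, Li and Rohwedder~\cite{BLR} gives factors $n^\epsilon$ in time $n^{O(1/\epsilon)}$ (see the discussion in~\cite{KS}).

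The closest argument to ours is the bounded treewidth algorithm of~\cite{KN}. It connects and contracts small separators so that all non-tree edges become back edges, and then discards the back edges. This last step needs the separators to be small. We keep the back edges and let the LP choose among them.

\textbf{$k$-trees and $k$-multicast.} Khandekar, Kortsarz and Nutov~\cite{KKN} gave a $\widetilde O(\sqrt k)$-approximation for minimum degree Steiner $k$-tree, and \cite{KN} reduces this problem to the group problem with a loss of $O(\log k)$. Ravi~\cite{Ravi} related telephone schedules to trees of small degree and diameter. Hathcock, Kortsarz and Ravi~\cite{HKR} obtained ratio $\widetilde O(t^{1/3})$ for undirected $k$-multicast. Kamali and Seyed-Javadi~\cite{KS} recently obtained $O(k^\epsilon)$ in time $n^{O(1/\epsilon)}$ and $O(\log^4k)$ in time $n^{O(\log k)}$, even in digraphs. On undirected graphs, Theorem~\ref{thm:depth} improves on their polynomial time ratio unless $k$ is itself polylogarithmic in $t$. Both papers assign regions of the graph to entry vertices of limited degree, as our hooks do.

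\textbf{Separators and rounding.} The shortest path separators used in~\cite{IRRS} are Thorup's~\cite{Thorup}. Growing a path toward the heavy side of an arbitrary graph is an argument that goes back to Gy\'arf\'as~\cite{Gy}. Hierarchies of low-degree trees also appear in data structures for vertex failures~\cite{DP,Long}. Our rounding combines known tools: the assignment rounding of Lenstra, Shmoys and Tardos~\cite{LST}, the tree rounding of~\cite{GKR} with scaled-up probabilities (a device also used in~\cite{Guo}), and pipage rounding~\cite{AS}.

\section{LP Rounding for Hook Systems}
\label{sec:round}

In this section we isolate the problem of attaching the parts of a recursive decomposition to the separators above them. Sections~\ref{sec:dfs} and~\ref{sec:depth} apply the result to two different decompositions.

\begin{definition}
A \emph{hook system} consists of:
\begin{enumerate}
\item a rooted tree $H$, whose vertices we call \emph{nodes}, with root $o$;
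\item a set of \emph{ports}, where port $v$ has a \emph{home} node $h(v)$ and an integer capacity $\beta_v\ge1$;
\item for each node $C\ne o$, a set $N(C)$ of ports whose homes are proper ancestors of $C$;
\item sets of nodes $\Gamma_1,\dots,\Gamma_m$, called groups.
\end{enumerate}
A \emph{selection} is a set $A\ni o$ of nodes together with a \emph{hook} $\phi(C)\in N(C)$ for each $C\in A\setminus\{o\}$, such that $h(\phi(C))\in A$. The \emph{load} of port $v$ is $|\phi^{-1}(v)|$. The selection \emph{meets} group $i$ if $A\cap\Gamma_i\neq\emptyset$. It is \emph{closed} if $A$ contains all ancestors of its members.
\end{definition}

We write $H_C$ for the set of descendants of $C$ in $H$, including $C$.

\subsection{Linear Program for Hooks}

The following program relaxes the problem of meeting as many groups as possible with a closed selection. The variable $y_C$ indicates that $C$ is selected, $a_{C,v}$ that its hook is $v$, and $f_i(D)$ that $D$ is the node representing group $i$.
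\[
\begin{array}{lll}
\mbox{maximize} & \sum_i z_i & (\mbox{HOOK-LP})\\[2pt]
\mbox{subject to} & y_o=1,\quad y_D\le y_C & \forall C \mbox{ and every child } D \mbox{ of } C\\[2pt]
& \sum_{v\in N(C)}a_{C,v}=y_C & \forall C\ne o\\[2pt]
& \sum_{C:\,v\in N(C)}a_{C,v}\le\beta_v\,y_{h(v)} & \forall \mbox{ ports } v\\[2pt]
& \sum_{D\in\Gamma_i\cap H_C}f_i(D)\le y_C & \forall i,\ \forall C\\[2pt]
& \sum_{D\in\Gamma_i}f_i(D)=z_i & \forall i\\[2pt]
& y,a,f\ge0.
\end{array}
\]
The program has polynomial size, and it forces $z_i\le1$. A closed selection with loads at most $\beta_v$ that meets $k$ groups gives a $0/1$ solution of value $k$. We prove the following converse, in which the selection produced need not be closed.

\begin{theorem}
\label{thm:round}
Given a feasible solution of HOOK-LP and a rational $\lambda\ge1$, one can find in deterministic polynomial time a selection in which every port $v$ has load at most $\lceil\lambda\beta_v\rceil+1$, such that:
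\begin{enumerate}
\item[(a)] for every $\theta>0$ with $\lambda(1-e^{-\theta})\ge\theta$, it misses at most $\sum_ie^{-\theta z_i}$ groups;
\item[(b)] if $\lambda=1$ and every group is a single node, it meets at least $\sum_iz_i$ groups.
\end{enumerate}
\end{theorem}

\subsection{Preliminaries}

Delete all nodes with $y_C=0$. They form whole subtrees of $H$ and carry no $f$-value, so nothing is lost. We first give every remaining node a single hook, by the argument of~\cite{LST}.

\begin{lemma}
\label{lem:assign}
In polynomial time one can choose $\phi(C)\in N(C)$ for all $C\ne o$ so that, for each port $v$, the nodes hooked to $v$, with at most one exception, have total $y$-value at most $\beta_vy_{h(v)}$.
\end{lemma}

\begin{proof}
Consider the bipartite graph of pairs $(C,v)$ with $a_{C,v}>0$. While it has a cycle, alternately raise and lower $a$ along the cycle by a common amount until some entry vanishes. This preserves the sum at every node and port, and leaves a forest. Root each tree of the forest at a port. If a node $C$ has a child port, hook $C$ to one such port and call $C$ exceptional. Each port has at most one parent, so it receives at most one exceptional node. Any other node $C$ is a leaf whose parent port $v$ has $a_{C,v}=y_C$, and we hook $C$ to $v$. The capacity constraint of $v$ bounds the total $y$-value of these nodes.
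\end{proof}

Let $F$ be the tree on the same nodes in which the parent of $C$ is $\pi(C)=h(\phi(C))$. Let $g_i(C)$ be the total $f_i$-value in the subtree of $F$ rooted at $C$. Since $\pi(C)$ is a proper ancestor of $C$ in $H$, that subtree is contained in $H_C$. Hence, however the hooks were chosen,
\begin{equation}
\label{eq:F}
y_C\le y_{\pi(C)},\qquad g_i(C)\le y_C,\qquad g_i(o)=z_i .
\end{equation}

Given numbers $p_C\in[0,1]$ for the nodes $C\ne o$, define $\mu_i(C)=0$ if $C\in\Gamma_i$, and otherwise
\[
\mu_i(C)=\prod_{D:\,\pi(D)=C}\bigl(1-p_D(1-\mu_i(D))\bigr).
\]
If the edge of $F$ above each $D$ is kept independently with probability $p_D$, then $\mu_i(C)$ is the probability that no kept path leads down from $C$ to $\Gamma_i$. Put $\Phi(p)=\sum_i\mu_i(o)$. This function is nonincreasing in every $p_D$ and can be evaluated in polynomial time.

\subsection{The Rounding Algorithm}

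Algorithm~\ref{alg:round} starts from the probabilities of~\cite{GKR}, scaled by $\lambda$ at every edge. It then makes them integral without increasing $\Phi$.

\begin{algorithm}[h]
\caption{Round-Hooks$(y,a,f,\lambda)$}
\label{alg:round}
\begin{algorithmic}[1]
\STATE Fix the hooks $\phi$ by Lemma~\ref{lem:assign} and form the tree $F$.
\STATE Set $p_C\leftarrow\min\{1,\lambda y_C/y_{\pi(C)}\}$ for all $C\ne o$.
\WHILE{two nodes $D,D'$ with the same hook both have fractional $p$-values}
\STATE Replace $(p_D,p_{D'})$ by $(p_D+s,\,p_{D'}-s)$, where $s$ is the largest or the smallest value that keeps both in $[0,1]$, whichever gives the smaller $\Phi$.
\ENDWHILE
\STATE Round every remaining fractional $p_C$ up to $1$.
\STATE Output the set $A$ of nodes joined to $o$ by edges of $F$ with $p=1$, with their hooks.
\end{algorithmic}
\end{algorithm}

\subsection{Performance Ratio}

Theorem~\ref{thm:round} follows from a bound on the initial value of $\Phi$ and the fact that $\Phi$ never grows.

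\begin{lemma}
\label{lem:miss}
If $\theta>0$ and $\lambda(1-e^{-\theta})\ge\theta$, then after Step 2 we have $\mu_i(C)\le\exp(-\theta g_i(C)/y_C)$ for all $i$ and $C$.
\end{lemma}

\begin{proof}
We use induction from the leaves of $F$. The claim is clear if $C\in\Gamma_i$. Otherwise $g_i(C)$ is the sum of $g_i(D)$ over the children $D$ of $C$ in $F$, so it suffices to bound the factor of $D$ in $\mu_i(C)$ by $\exp(-\theta g_i(D)/y_C)$. Let $\sigma=g_i(D)/y_D$, which lies in $[0,1]$ by~\eqref{eq:F}.

If $p_D=1$, the factor is $\mu_i(D)\le e^{-\theta\sigma}$, and $y_D\le y_C$ gives the bound. If $p_D=\lambda y_D/y_C$, then by concavity $1-\mu_i(D)\ge1-e^{-\theta\sigma}\ge\sigma(1-e^{-\theta})$. The factor is therefore at most
\[
\exp\Bigl(-\lambda\,\frac{y_D}{y_C}\,\sigma\,(1-e^{-\theta})\Bigr)\le\exp\Bigl(-\theta\,\frac{g_i(D)}{y_C}\Bigr).\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:pipage}
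Steps 3--6 take polynomial time and do not increase $\Phi$. At the end, at most $\lceil\lambda\beta_v\rceil+1$ nodes hooked to any port $v$ have $p$-value $1$.
\end{lemma}

\begin{proof}
Nodes $D,D'$ with the same hook have the same parent $C$ in $F$. As a function of $s$, the value $\mu_i(C)$ has the form $\kappa\,(1-(p_D+s)\xi)(1-(p_{D'}-s)\xi')$ with constants $\kappa,\xi,\xi'\ge0$. The coefficient of $s^2$ is $-\kappa\xi\xi'\le0$, so this function is concave. Further, $\mu_i(o)$ depends on $s$ only through $\mu_i(C)$, and is an affine nondecreasing function of it. Thus $\Phi$ is concave in $s$, and one of the two extreme values of $s$ is at least as good as $s=0$. Step 6 cannot increase $\Phi$ either.

Every iteration makes another variable integral, and a common denominator of the initial values remains one throughout. This bounds the running time. By Lemma~\ref{lem:assign}, after Step 2 the $p$-values of the nodes hooked to $v$ sum to at most $\lambda\beta_v+1$. The loop preserves this sum and leaves at most one of its terms fractional, so Step 6 replaces the sum by its ceiling.
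\end{proof}

The output is a selection, because $A$ contains $\pi(C)$ whenever it contains $C\neq o$. For integral $p$, the value $\Phi(p)$ is the number of groups that $A$ misses. By Lemma~\ref{lem:pipage} the loads are as claimed, and this number is at most the value of $\Phi$ after Step 2. Lemma~\ref{lem:miss} at $C=o$ gives (a). For (b), let $\Gamma_i=\{D\}$. If $D$ was deleted then $z_i=0$. Otherwise the initial probabilities on the path of $F$ from $o$ to $D$ multiply to $y_D\ge z_i$. In both cases $\mu_i(o)\le1-z_i$. This proves Theorem~\ref{thm:round}.

\section{Approximating the minimum degree in general graphs}
\label{sec:dfs}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:ktree}. Let $H$ be a depth-first search tree of $G$ rooted at $r$. Every edge of $G$ joins a vertex to one of its ancestors in $H$. Hence every vertex outside $H_u$ with a neighbor in $H_u$ is a proper ancestor of $u$.

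We define a hook system on $H$. Each vertex $v$ is both a node and a port, with $h(v)=v$ and $\beta_v=b_v$. The set $N(u)$ consists of the vertices outside $H_u$ that have a neighbor in $H_u$, and $\Gamma_i=R_i$. The full procedure is Algorithm~\ref{alg:dfs}.

\begin{algorithm}[h]
\caption{LowDegreeTree$(G,r,b,\lambda)$}
\label{alg:dfs}
\begin{algorithmic}[1]
\STATE {\bf Separate the graph:} Compute $H$ and its hook system.
\STATE {\bf Choose the vertices:} Solve HOOK-LP and apply Round-Hooks to obtain $(A,\phi)$.
\STATE {\bf Connect them:} Start with $T=\{r\}$ and process the vertices $u\in A$ in order of nondecreasing depth in $H$. If $u\in T$, do nothing. Otherwise choose a neighbor $w\in H_u$ of $\phi(u)$, and add to $T$ the edge $\phi(u)w$ and the path of $H$ from $w$ up to $u$. Output $T$.
\end{algorithmic}
\end{algorithm}

The next two lemmas translate trees into closed selections, and arbitrary selections back into trees.

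\begin{lemma}
\label{lem:tosel}
If $T^*\ni r$ is a tree that respects $b$, there is a closed selection containing all vertices of $T^*$ in which every $v$ has load at most $b_v$.
\end{lemma}

\begin{proof}
Root $T^*$ at $r$ and order its vertices so that each comes after its parent in $T^*$. Let $A$ be the set of $u$ such that $H_u$ meets $T^*$. This set contains all ancestors of its members. For $u\in A$, let $w(u)$ be the first vertex of $T^*$ that lies in $H_u$. For $u\in A\setminus\{r\}$ with parent $u'$ in $H$, define the hook as follows.
\begin{enumerate}
\item[(i)] If $w(u)=w(u')$, let $\phi(u)=u'$.
\item[(ii)] Otherwise let $\phi(u)$ be the parent of $w(u)$ in $T^*$. This vertex precedes $w(u)$, so it lies outside $H_u$.
\end{enumerate}
In both cases $\phi(u)\in N(u)$. In particular $\phi(u)$ is an ancestor of $u$ and belongs to $A$.

A vertex $v$ receives at most one hook of type (i), because at most one of its children in $H$ has $w(v)$ in its subtree. The root receives none, because $w(r)=r$.

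For a fixed $w$, the vertices $u$ with $w(u)=w$, if there are any, form a path of $H$ going up from $w$. Only the top of this path can be of type (ii). So the number of type (ii) hooks at $v$ is at most the number of children of $v$ in $T^*$.

The load of $v$ is therefore at most $b_r$ if $v=r$, at most $(b_v-1)+1$ if $v$ is another vertex of $T^*$, and at most $1\le b_v$ if $v\notin T^*$.
\end{proof}

\begin{lemma}
\label{lem:totree}
For any selection $(A,\phi)$, Step 3 builds a tree that contains $A$ and in which the degree of each vertex is at most its load plus $2$.
\end{lemma}

\begin{proof}
Consider the moment when some $u\notin T$ is processed. The vertex $\phi(u)$ belongs to $A$ and has smaller depth, so it is already in $T$.

We claim that $T$ is disjoint from $H_u$ at this moment. Apart from $r$, the vertices of $T$ lie on upward paths of $H$ whose top ends were processed earlier. These top ends are no deeper than $u$. So if one of the paths contained a vertex of $H_u$, it would also contain $u$, contrary to $u\notin T$.

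The step thus attaches a path of new vertices to $\phi(u)$ by one of its ends, and $T$ remains a tree. A vertex has degree at most $2$ when it enters $T$. Afterwards it gains at most one edge for each vertex hooked to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:tosel}, HOOK-LP has value $m$, so an optimal solution has $z_i=1$ for all $i$. Let $\theta=\ln(m+1)$. Then
\[
\frac{\theta}{1-e^{-\theta}}=\ln m+\ln\Bigl(1+\frac1m\Bigr)+\frac{\ln(m+1)}m\le\ln m+2\ln2 ,
\]
so any rational $\lambda\in[\ln m+2\ln 2,\ \ln m+2]$ satisfies the condition of Theorem~\ref{thm:round}(a). The selection misses at most $m/(m+1)<1$ groups, hence none. By Lemma~\ref{lem:totree}, the degree of $v$ in $T$ is at most $\lceil\lambda b_v\rceil+3\le(\ln m+2)b_v+4$.

Instances with optimal degree at most $1$ are solved by inspection. When $OPT\ge2$, the bound is at most $(\ln m+4)\,OPT$.
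\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ktree}]
Make each terminal a group and take $\lambda=1$. By Lemma~\ref{lem:tosel}, HOOK-LP has value at least $k$. Theorem~\ref{thm:round}(b) gives a selection with at least $k$ terminals and loads at most $b_v+1$. Lemma~\ref{lem:totree} turns it into a tree with degrees at most $b_v+3$.
\end{proof}

\section{A polylogarithmic approximation for telephone $k$-multicast}
\label{sec:depth}

In this section we prove Theorem~\ref{thm:depth}. Call the $t$ vertices of $\{r\}\cup\bigcup_iR_i$ \emph{terminals}, and delete all edges longer than $L$. We may assume $L>0$, since otherwise all remaining lengths are zero and any positive $L$ will do. Set
\[
\eta=\lfloor\log t\rfloor+1,\qquad\gamma=\frac1{4\eta},\qquad J=\Bigl\lceil\frac1\gamma\ln\frac t\gamma\Bigr\rceil,\qquad\rho=JL=O(L\log^2t).
\]
As in~\cite{IRRS}, we can afford to lose an $O(\gamma)$ fraction of the solution at each level of a recursion of logarithmic depth. We begin with the separator.

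\begin{lemma}
\label{lem:sep}
Let $G'$ be a graph with $\tau$ terminals, $1\le\tau\le t$. In polynomial time one can find a connected subgraph $S$ that contains a terminal, has maximum degree at most $2\eta+2$ and diameter at most $4\eta\rho$, and has the following property. In $G'-V(S)$, every ball of radius $\rho$ centered at a terminal contains at most $\tau/2$ terminals.
\end{lemma}

\begin{proof}
Start with $S_{-1}$ empty. In step $j=0,1,\dots$, look for a terminal $u_j$ of $G'-V(S_{j-1})$ whose ball $B_j$ of radius $\rho$ in that graph contains more than $\tau/2$ terminals. If there is none, stop and return $S_{j-1}$; if this happens at $j=0$, return any single terminal instead.

Let $S_0=\{u_0\}$. For $j\ge1$, let $j'$ be obtained from $j$ by clearing the lowest $1$ in its binary expansion. The balls $B_j$ and $B_{j'}$ each contain a majority of the terminals, so they intersect. Both avoid $S_{j'-1}$. Hence there is a simple path $Q_j$ from $u_j$ to $u_{j'}$ that has length at most $2\rho$ and avoids $S_{j'-1}$. Put $S_j=S_{j-1}\cup Q_j$.

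The $u_j$ are distinct terminals, so every index is less than $t$ and has at most $\eta$ bits. Every vertex of $Q_j$ reaches $u_0$ along $Q_j,Q_{j'},\dots$, using one path for each $1$ in $j$. This bounds the diameter.

For the degree, let $v$ first appear in $S_i$, and suppose $v\in Q_j$ with $j>i$. Since $Q_j$ avoids $S_{j'-1}$, we have $j'\le i<j$. If $j-j'=2^a$, then $j$ is the smallest multiple of $2^a$ that exceeds $i$. So $j$ is determined by $a$, which takes at most $\eta$ values. Thus $v$ lies on at most $\eta+1$ of the paths.
\end{proof}

Algorithm~\ref{alg:dec} alternates these separators with standard random ball carving~\cite{Bartal}. Called on $V$, it builds a tree $H$ of vertex sets that we call \emph{pieces}. Each piece $C$ has a \emph{core} $S_C$.

\begin{algorithm}[h]
\caption{Decompose$(C)$}
\label{alg:dec}
\begin{algorithmic}[1]
\STATE If $C=V$, let $S_C=\{r\}$. Otherwise let $S_C$ be given by Lemma~\ref{lem:sep} for $G[C]$.
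\STATE $W\leftarrow C\setminus V(S_C)$.
\WHILE{$W$ contains a terminal $u$}
\STATE Draw an integer $X\ge0$ with $\Pr[X=x]=\gamma(1-\gamma)^x$.
\STATE Make the ball of radius $L\min\{X,J\}$ around $u$ in $G[W]$ a child of $C$, and remove it from $W$.
\ENDWHILE
\STATE Run Decompose on every child of $C$.
\end{algorithmic}
\end{algorithm}

The cores are vertex-disjoint. Each non-root piece contains a terminal and induces a graph of diameter at most $2\rho$, and each of its children has at most half of its terminals. Hence $H$ has depth at most $\eta$, and a vertex lies in at most $\eta$ non-root pieces.

We turn $H$ into a hook system. The ports are the core vertices. A vertex $v$ of $S_C$ has home $C$ and capacity $\beta_v=\eta b_v$. The set $N(C)$ consists of the vertices in cores of proper ancestors of $C$ that have a neighbor in $C$. The group $\Gamma_i$ consists of the pieces whose cores meet $R_i$.

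\begin{lemma}
\label{lem:split}
Condition on a piece $C$ and its core. Let $P$ be a path of length at most $L$ in $G[C]-V(S_C)$ that contains a terminal. With probability at least $1-2\gamma$, one child of $C$ contains all of $P$.
\end{lemma}

\begin{proof}
Some ball meets $P$, since $P$ contains a terminal. Consider an iteration that starts with all of $P$ in $W$. Let $d\le\infty$ be the distance from $u$ to $P$ in $G[W]$, and let $x=\lceil d/L\rceil$. If $x<J$, the ball meets $P$ exactly when $X\ge x$, and it contains $P$ when $X\ge x+1$. If $x\ge J$, the ball meets $P$ with probability at most $(1-\gamma)^J\le\gamma/t$. In either case, the probability that the ball meets $P$ without containing it is at most $\gamma\Pr[\mbox{the ball meets }P]+\gamma/t$. There are at most $t$ iterations, and only one ball is the first to meet $P$. Summing gives at most $2\gamma$.
\end{proof}

\begin{lemma}
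\label{lem:lucky}
Suppose a tree $T^*$ of depth at most $L$ respects $b$ and meets $k'$ groups. With probability at least $1/3$, HOOK-LP has value at least $k'/4$.
\end{lemma}

\begin{proof}
Let $u$ be a terminal of $T^*$ and let $P_u$ be the path of $T^*$ from $r$ to $u$. For a piece $C$ with $u\in C\setminus V(S_C)$, let $P(u,C)$ be the longest final segment of $P_u$ inside $C\setminus V(S_C)$. Call $u$ \emph{lucky} if each such segment lies in one child of $C$. Such pieces $C$ have children, so there is at most one at each of the depths $0,\dots,\eta-1$ and none deeper. By Lemma~\ref{lem:split}, $u$ is lucky with probability at least $1-2\gamma\eta=1/2$.

Let $u$ be lucky, and let $V=C_0\supset C_1\supset\dots\supset C_d$ be the pieces containing it. Then $u$ lies in the core of $C_d$. We claim that for $0\le j<d$, the vertex preceding $P(u,C_j)$ on $P_u$ lies in the core of one of $C_0,\dots,C_j$. For $j=0$ this vertex is $r$. For $j\ge1$, the segment $P(u,C_{j-1})$ lies in $C_j$. By induction it is preceded by a vertex of an earlier core, which is outside $C_j$. So $P(u,C_j)$ is either this whole segment or the part after its last vertex in $S_{C_j}$, and the claim follows.

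Since $P(u,C_j)$ lies in $C_{j+1}$, the claim shows that every non-root piece $C$ containing $u$ also contains a child in $T^*$ of some $v\in N(C)$. Select all pieces that contain a lucky terminal (the root $r$ is one), and hook each non-root piece to such a $v$. This selection is closed. Its load at $v$ is at most $\eta b_v$, because each child of $v$ in $T^*$ lies in at most $\eta$ non-root pieces. It meets every group with a lucky terminal.

Fix one terminal of $T^*$ in each of the $k'$ groups. The expected number of these groups whose terminal is unlucky is at most $k'/2$. By Markov's inequality, it exceeds $3k'/4$ with probability at most $2/3$.
\end{proof}

\begin{lemma}
\label{lem:build}
Given a selection with loads at most $2\eta b_v+1$, one can find a subgraph that contains the cores of all selected pieces, has degree $O(\eta b_v)$ at every $v$, and joins each of its vertices to $r$ by a path of length $O(\eta^2\rho)$.
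\end{lemma}

\begin{proof}
Start with $r$. For each selected $C\ne V$, add the core $S_C$, an edge from $\phi(C)$ to a vertex $w\in C$, and a shortest path in $G[C]$ from $w$ to $S_C$. Every vertex added for $C$ is then within distance $L+2\rho+4\eta\rho$ of $\phi(C)$. The vertex $\phi(C)$ lies in the core of a selected proper ancestor, so at most $\eta$ such steps lead to $r$. A vertex $v$ gets at most $2\eta+2$ edges from its core, at most $2$ more from each non-root piece containing it, and one from each piece hooked to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
We work in phases. Suppose $k'\geq 1$ more groups are needed, and leave the groups already met out of the LP. The promised tree meets at least $k'$ of the others. Repeat Decompose until HOOK-LP has value at least $k'/4$. By Lemma~\ref{lem:lucky}, $O(\log(nk))$ attempts suffice with high probability, and we give up after that many.

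Apply Theorem~\ref{thm:round}(a) with $\lambda=2$ and $\theta=1$. The selection meets at least $\sum_i(1-e^{-z_i})\ge\frac12\sum_iz_i\ge k'/8$ new groups, and Lemma~\ref{lem:build} connects them to $r$. After $O(\log k)$ phases we have met $k$ groups. A shortest path tree from $r$ in the union of the subgraphs has depth $O(\eta^2\rho)=O(L\log^4t)$ and degrees $O(b_v\log t\log k)$.

For $k$-multicast, use unit lengths and singleton groups. In an optimal schedule, the calls that first inform each vertex form a tree of depth and degree at most $OPT$. We try all values $L=b_v\le n$, one of which is $OPT$, and prune the resulting tree to the paths from $r$ to $k$ terminals. Let it have depth $D$ and maximum degree $\Delta$. Let each vertex call its children one after another, starting with a child that has the most leaves in its subtree. A path from the root passes through at most $\log k$ children that are not called first, and each delays the message by at most $\Delta$ rounds. The schedule has length at most $D+\Delta\log k=O(OPT\log^4t)$, as $k\le t$.
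\end{proof}

\section{Edge costs}
\label{sec:cost}

In this section we prove Theorem~\ref{thm:cost}. We treat an LP solution as a vector of capacities and round it on a congestion-based decomposition. This approach was used without degree bounds by Chalermsook, Grandoni and Laekhanukit~\cite{CGL}. To control degrees we need a decomposition whose flows stay inside their clusters, and we use that of Bienkowski, Korzeniowski and R\"acke.

\begin{theorem}[\cite{BKR}]
\label{thm:bkr}
Let $G$ be a connected $N$-vertex graph with positive edge capacities of polynomially bounded ratio. In polynomial time one can partition $V$ recursively into \emph{clusters}, down to singletons, so that the following holds for some $\alpha=\Theta(\log^3N)$ and every non-singleton cluster $C$.
\begin{enumerate}
\item Every child of $C$ has at most $\frac23|C|$ vertices.
\item For $u\in C$, let $w_C(u)$ be the capacity of the edges at $u$ that leave the child of $C$ containing $u$, and let $W_C=\sum_{u\in C}w_C(u)$. The demands $w_C(u)w_C(s)/W_C$, for all ordered pairs $u,s\in C$, can be routed simultaneously inside $G[C]$ with congestion at most $\alpha$.
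\end{enumerate}
\end{theorem}

\subsection{Linear Program for Costs and Degrees}

Drop repeated groups and groups containing $r$. Guess the most expensive edge of an optimal tree, delete all more expensive edges, and keep the component of $r$. Attach to $r$ a path of $3n$ new vertices with degree bounds $2$ and edges of cost zero. Make its far end a new group, and raise $b_r$ by one. The graph now has $N\le4n$ vertices. With $c$ the cost vector, we solve
\[
\begin{array}{lll}
\mbox{minimize} & c\cdot x & (\mbox{COST-LP})\\
\mbox{subject to} & x(\delta(U))\ge1 & \forall i,\ R_i\subseteq U\subseteq V\setminus\{r\}\\
& x(\delta(v))\le b_v & \forall v\in V\\
& x(\delta(v))\le b_v\,x(\delta(U)) & \forall v\in U\subseteq V\setminus\{r\}\\
& 0\le x\le1.
\end{array}
\]
The third constraint is valid because a tree containing both $r$ and $v$ has an edge leaving $U$. All constraints can be separated by minimum cut computations.

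Let $M=2N|E|$ and $\bar x_e=(\lfloor Mx_e\rfloor+1)/M$. Then $x\le\bar x\le x+1/M$ and $c\cdot\bar x\le2\,OPT$. Apply Theorem~\ref{thm:bkr} with capacities $\bar x$, and decompose its flows into simple paths. Each vertex lies in at most $\nu=O(\log n)$ clusters. Set $y_V=1$, and $y_D=\min\{y_C,\bar x(\delta(D))\}$ for each child $D$ of $C$. Call a cluster \emph{large} if its $y$-value is at least $1/(2N)$.

A cluster other than $V$ has fewer than $3n$ vertices. If it contains $r$, it therefore cuts an edge of the new path, and such an edge has $x_e=1$. So all clusters containing $r$ have $y$-value $1$. Moreover, for every cluster $C$,
\begin{equation}
\label{eq:cut}
y_C=1\quad\mbox{or}\quad y_C=\bar x(\delta(U))\ \mbox{ for some } U \mbox{ with } C\subseteq U\subseteq V\setminus\{r\}.
\end{equation}
Together with the degree constraints, this gives
\begin{equation}
\label{eq:deg}
\bar x(\delta(v))\le b_vy_C+\frac1{2N}\le2b_vy_C\qquad\mbox{for every large $C$ and every $v\in C$.}
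\end{equation}

\subsection{The Rounding Algorithm and its Performance}

We repeat Algorithm~\ref{alg:cost} independently. A singleton is its own gate, the gate of an active non-singleton cluster $C\ne V$ is on the lists of both $C$ and its parent, and $\{r\}$ is always active. Thus each round connects all its active singletons to $r$.

\begin{algorithm}[h]
\caption{One round for COST-LP}
\label{alg:cost}
\begin{algorithmic}[1]
\STATE Activate $V$. Going down, activate each large child $D$ of an active cluster $C$ independently with probability $y_D/y_C$.
\STATE Every active $D\ne V$ independently draws a \emph{gate}, which is $u\in D$ with probability $\bar x(\delta(u)\cap\delta(D))/\bar x(\delta(D))$.
\FORALL{active non-singleton clusters $C$}
\STATE List the gates of the active children of $C$, followed by the gate of $C$ if $C\ne V$.
\STATE For every two consecutive entries $u,u'$, independently draw $s\in C$ with probability $w_C(s)/W_C$. Buy one path from the flow of the demand $(u,s)$ and one from that of $(u',s)$, each drawn in proportion to its flow value.
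\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{lemma}
\label{lem:costdeg}
One round has expected cost $O(\alpha\nu)\cdot OPT$. With probability $1-O(N^{-8})$, it buys $O(\alpha\nu b_v)$ edges at every vertex $v$.
\end{lemma}

\begin{proof}
Condition on a non-singleton cluster $C$ being active, which has probability $y_C$ if $C$ is large. Let $q(u,e)$ be the probability that the path drawn from $u$ to a random $s$ uses the edge $e$. This is zero unless $e$ lies inside $C$, and Theorem~\ref{thm:bkr} gives $\sum_uw_C(u)q(u,e)\le\alpha\bar x_e$.

The child $D\ni u$ puts $u$ on the list with probability at most $(y_D/y_C)\,w_C(u)/\bar x(\delta(D))\le w_C(u)/y_C$. If $C\neq V$, its own gate is $u$ with probability at most $w_C(u)/\bar x(\delta(C))\le w_C(u)/y_C$. Each entry starts at most two paths, so $C$ buys $e$ at most $4\alpha\bar x_e/y_C$ times in expectation. Multiplying by $y_C$ and summing over the at most $\nu$ clusters containing $e$ bounds the cost.

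Now fix $v\in C$, and let $\Lambda$ be the sum of $\sum_{e\in\delta(v)}q(u,e)$ over the entries $u$ of the list. It is a sum of independent variables in $[0,2]$, one for each child and at most one for $C$. By~\eqref{eq:deg}, its mean is at most $2\alpha\bar x(\delta(v))/y_C\le4\alpha b_v$. Given the list, the consecutive pairs buy independent numbers of edges at $v$, each at most $4$, with total mean at most $2\Lambda$. Since $\alpha b_v=\Omega(\log N)$, two applications of the Chernoff bound show that $C$ buys $O(\alpha b_v)$ edges at $v$ with probability $1-O(N^{-10})$. Only clusters containing $v$ buy edges at $v$, and a union bound finishes the proof.
\end{proof}

\begin{lemma}
\label{lem:hit}
One round connects any given group to $r$ with probability at least $1/(2\nu)$.
\end{lemma}

\begin{proof}
This is the usual second moment analysis of the rounding in~\cite{GKR}. The capacities $\bar x$ support a unit flow from $r$ to the group. Let $f(u)$ be the amount that ends at $u$. By~\eqref{eq:cut}, $f(C)\le y_C$ for every cluster $C$. In particular, the singletons that are not large receive at most $1/2$ in total. Let $Z$ be the sum of $f(u)/y_{\{u\}}$ over the active singletons, so that $\E Z\ge1/2$. Two large singletons $\{u\},\{u'\}$ with smallest common cluster $C$ are both active with probability $y_{\{u\}}y_{\{u'\}}/y_C$. Therefore
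\[
\E Z^2\le\sum_{\{u\}\ \mathrm{large}}f(u)\sum_{C\ni u}\frac{f(C)}{y_C}\le\nu\,\E Z,
\]
and $\Pr[Z>0]\ge(\E Z)^2/\E Z^2\ge1/(2\nu)$.
\end{proof}

Run $\lceil2\nu\ln(10m)\rceil$ rounds, which is $O(n\log n)$ because $m\le2^n$. By Lemma~\ref{lem:hit}, all original groups are connected to $r$ with probability at least $9/10$. By Lemma~\ref{lem:costdeg}, Markov's inequality and a union bound, with constant probability the total cost is also $O(\alpha\nu^2\log m)\cdot OPT$ and each degree is $O(\alpha\nu^2\log m)\cdot b_v$. Remove the added path and output a spanning tree of the component of $r$ in the bought edges. Since $\alpha\nu^2=O(\log^5n)$, Theorem~\ref{thm:cost} follows.

\end{document}
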